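\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.54cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\af}{\mathrm{af}}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\n}{\mathfrak n}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\WW}{\mathbb W}
\newcommand{\MM}{\mathbb M}
\newcommand{\cD}{\mathcal D}
\newcommand{\sD}{\mathsf D}
\newcommand{\sv}{\mathsf v}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\om}{\omega}
\newcommand{\te}{\tilde e}
\newcommand{\tf}{\tilde f}
\newcommand{\pair}[2]{\langle #1,#2\rangle}
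\DeclareMathOperator{\QLS}{QLS}
\DeclareMathOperator{\QB}{QB}
\DeclareMathOperator{\Deg}{Deg}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\gch}{gch}

\begin{document}

\title[Kirillov--Reshetikhin crystals with an extra factor]
{A uniform model for Kirillov--Reshetikhin crystals\\ with an arbitrary irreducible factor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Quantum Lakshmibai--Seshadri paths compute the graded character of a fusion product of one-column Kirillov--Reshetikhin modules, and identify it with a Macdonald polynomial at $t=0$. In all untwisted types, we extend the graded model, its energy formula and this identity to fusion products with one further factor. That factor may be any finite-dimensional irreducible $\g$-module, or any $\g$-stable affine Demazure module. This proves the Feigin--Loktev conjecture for these products. We also show that the conjecture is false in general: in type $D_4$, the graded character of a fusion product of irreducible modules can depend on the evaluation points.
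\end{abstract}

\maketitle

\section{Introduction}

The purpose of this paper is to carry the uniform model of Lenart, Naito, Sagaki, Schilling and Shimozono \cite{LNSSS,LNSSS2} beyond Kirillov--Reshetikhin (KR) modules. Their theorem realizes a tensor product of one-column KR crystals as the set $\QLS(\la)$ of quantum Lakshmibai--Seshadri (LS) paths, and reads off the energy from the parabolic quantum Bruhat graph. It follows that $P_\la(q,0)=X_\la(q)$. Here $P_\la(q,t)$ is the Macdonald polynomial, and $X_\la(q)$ is the graded character of the fusion product $W(\om_{i_1})*\cdots*W(\om_{i_p})$ of one-column KR modules, with $\la=\sum_k\om_{i_k}$.

We insert into this product the irreducible module $V(\mu)$ of an \emph{arbitrary} dominant weight $\mu$. We give an explicit energy function on $B(\mu)\otimes\QLS(\la)$ which computes the grading, and we prove that
\begin{equation}\label{eq:intro}
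\gch\bigl(V(\mu)*W(\om_{i_1})*\cdots*W(\om_{i_p})\bigr)
=\sD_{w_0}\bigl(e^{\mu}\cdot w_0E_{w_0\la}(q^{-1},\infty)\bigr).
\end{equation}
In this formula $\sD_{w_0}$ is the Weyl symmetrizer and $E_{w_0\la}(q,t)$ is a nonsymmetric Macdonald polynomial. The energy formula of \cite{LNSSS} and the equality $P=X$ are the case $\mu=0$.

We start from the conjecture of Feigin and Loktev \cite{FeL} that a fusion product does not depend on the points at which its factors are placed. A formula like \eqref{eq:intro} is possible only if this holds for the graded character. The conjecture is known for one-column KR modules \cite{CL,FoL,Na1}, and for arbitrary KR modules \cite{AK,DK1,Na3}. It is also known for certain products of Demazure modules (see \cite{CSVW}). An irreducible factor $V(\mu)$ is allowed there, but the level of the other factors has to grow with $\mu$. In our setting they remain as small as possible. For products with two factors, see \cite{Fo}.

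The model itself has since been developed in several directions. These include semi-infinite paths and level-zero Demazure modules \cite{INS,NS,Ka}, the specialization $t=\infty$ \cite{NNS,FM}, twisted types \cite{AdK}, and families of multi-column KR crystals \cite{LS,JS}. The finite crystals modeled in these works come from quantum affine algebras. In general $V(\mu)$ has no quantum affine analogue, so the usual definition of energy by combinatorial $R$-matrices does not apply to it.

Our method is to view $V(\mu)$ as the top layer of an affine highest weight module. This lifts the fusion product to a submodule of a tensor product of highest weight and level-zero modules. By results of Kashiwara \cite{K05} and Beck--Nakajima \cite{BN}, the lift has a global basis, and the basis shows that it is free over a ring of symmetric polynomials. Deducing independence of the points from freeness is a familiar step; see for instance \cite{DF}. The argument applies equally well with $V(\mu)$ replaced by a generalized Demazure module in the sense of Definition~\ref{def:datum}.

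One would like such a model for any number of arbitrary irreducible factors. We prove that there is none, because the Feigin--Loktev conjecture fails for irreducible modules of type $D_4$, even for graded characters. We also show that our extra factor cannot be an arbitrary graded highest weight module. We do not decide whether independence holds for $V(\mu)$ together with arbitrary multi-column KR modules, or for irreducible modules in type $A$.

Section~\ref{s2} collects the known results that we use, and Section~\ref{s3} constructs the lift. The model and its energy function are given in Section~\ref{s4} (Theorems~\ref{thm:main} and~\ref{thm:irr}). Section~\ref{s5} contains the identities with Macdonald polynomials, and Section~\ref{s6} the counterexamples (Theorem~\ref{thm:counter} and Proposition~\ref{prop:counter}).

\section{Background}\label{s2}

\subsection{Untwisted affine root datum}

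Let $\g=\n^-\oplus\h\oplus\n$ be a complex simple Lie algebra. We write $I$, $W$, $w_0$, $X$, $\Phi^+$ and $\theta$ for its Dynkin nodes, Weyl group, longest element, weight lattice, positive roots and highest root. For $\beta\in\Phi^+$, let $e_\beta$ and $f_\beta$ be root vectors of weights $\beta$ and $-\beta$.

The untwisted affine algebra $\g_\af$ has nodes $I_\af=I\sqcup\{0\}$, Weyl group $W_\af=\langle r_i\rangle$, null root $\delta$ and degree operator $d$. It contains $\g[z]$, and its positive part is $\n_\af=\n\oplus z\g[z]$. We identify $X$ with the level-zero weights killed by $d$, and put $q=e^\delta$. For $i\in I_\af$ and an affine weight $\xi$, set
\[
\sD_i=\frac{1-e^{-\alpha_i}r_i}{1-e^{-\alpha_i}},\qquad
i\star\xi=\begin{cases}r_i\xi&\text{if }\pair{\alpha_i^\vee}{\xi}>0,\\ \xi&\text{otherwise.}\end{cases}
\]
The product of the $\sD_i$ along a reduced word for $w$ is denoted by $\sD_w$. Tensor products of crystals follow Kashiwara's convention. For a subset $C$ of a crystal, put $F_iC=\bigcup_{k\ge0}\tf_i^kC\setminus\{0\}$.

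\subsection{Quantum LS paths}

Fix a dominant weight $\la=\sum_im_i\om_i\in X$, and put $(q)_\la=\prod_i\prod_{k=1}^{m_i}(1-q^k)$. Let $W_J$ be the stabilizer of $\la$ in $W$, and let $\lfloor w\rfloor\in W^J$ be the shortest element of $wW_J$. Let $\QB(W^J)$ be the parabolic quantum Bruhat graph \cite[\S2.3]{LNSSS}. For $x,y\in W^J$, let $\wt_\la(y\Rightarrow x)$ be the sum of $\pair{\beta^\vee}{\la}$ over the labels $\beta$ of the quantum edges in a shortest directed path from $y$ to $x$. It does not depend on the choice of that path.

An element of $\QLS(\la)$ has the form $\eta=(x_1,\dots,x_s;\sigma_0,\dots,\sigma_s)$, with $x_u\ne x_{u+1}$ in $W^J$ and rational numbers $0=\sigma_0<\dots<\sigma_s=1$. One requires a directed path from $x_{u+1}$ to $x_u$ whose labels satisfy $\sigma_u\pair{\beta^\vee}{\la}\in\Z$. By \cite{LNSSS,LNSSS2}, the crystal $\QLS(\la)$ is the tensor product, over $i\in I$, of $m_i$ copies of the $i$-th one-column KR crystal.

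For $\xi=x_0\la+n\delta\in W_\af\la$ with $x_0\in W^J$, define
\begin{equation}\label{eq:degxi}
\Deg_\xi(\eta)=-n-\sum_{u=0}^{s-1}(1-\sigma_u)\wt_\la(x_{u+1}\Rightarrow x_u),\qquad
Q_\xi=\sum_{\eta\in\QLS(\la)}q^{-\Deg_\xi(\eta)}e^{\wt\eta}.
\end{equation}
If $\xi=w_0\la$, the term $u=0$ vanishes, and $\Deg_\xi$ is the energy function $\Deg$ of \cite{LNSSS}. By \cite{LNSSS2} and \cite{NNS}, respectively,
\begin{equation}\label{eq:mac}
Q_{w_0\la}=P_\la(q,0),\qquad Q_\la=w_0E_{w_0\la}(q^{-1},\infty).
\end{equation}

\subsection{Weyl modules and fusion products}

The global Weyl module $\WW(\la)$ is the universal $\g$-integrable $\g[z]$-module generated by a vector $w_\la$ of weight $w_0\la$ with $\n^-[z]w_\la=0$. Imposing $z\h[z]w_\la=0$ gives the local Weyl module $W(\la)$. The modules $W(\om_i)$ are the graded one-column KR modules. With $\gch M=\sum_nq^n\ch M_n$, it is known \cite{FoL,Na1,CI} that
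\begin{equation}\label{eq:weyl}
\gch W(\la)=P_\la(q,0),\qquad \gch\WW(\la)=P_\la(q,0)/(q)_\la .
\end{equation}
In particular $\dim W(\la)=|\QLS(\la)|$ is multiplicative in $\la$.

Let $M_0,\dots,M_p$ be finite-dimensional graded $\g[z]$-modules, each generated by a highest (equivalently, lowest) weight vector of degree zero. Irreducible $\g$-modules are examples, with $z\g[z]$ acting by zero. Let $M^c$ be the pullback of $M$ along $z\mapsto z+c$. For distinct $c_0,\dots,c_p\in\C$, the module $\bigotimes_kM_k^{c_k}$ is generated by the tensor product $m$ of the generators. It is filtered by the subspaces $U(\g[z])_{\le n}m$, where $n$ bounds the degree in $z$. The associated graded module is the \emph{fusion product} $M_0*\cdots*M_p$ at these points \cite{FeL}. Translating all the points does not change it.

\subsection{Global bases}

Let $\mathbf U=U_\sv(\g_\af)$, with positive part $\mathbf U^+$. A subspace $N$ of an integrable module with a global basis is \emph{based} if it is spanned by global basis vectors $G(b)$, $b\in B(N)$. Its specialization $N^1$ is the $\C$-span of these vectors at $\sv=1$. We use the following facts; see \cite[\S2]{K05}.
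\begin{itemize}
\item[(G1)] If $M$ has a global basis and $\La$ is dominant, then $V(\La)\otimes M$ has a global basis. Its crystal lattice, crystal and integral form are the tensor products of those of the factors. Its bar involution is determined by $\overline{u_\La\otimes m}=u_\La\otimes\overline m$. In particular $G(u_\La\otimes b)=u_\La\otimes G(b)$.
\item[(G2)] If $N$ is a based $\mathbf U^+$-submodule, then $B(N)\cup\{0\}$ is stable under every $\te_j$. Moreover $F_iN:=\sum_kf_i^kN$ is a based $\mathbf U^+$-submodule, with crystal $F_iB(N)$.
\item[(G3)] If $\varepsilon_i(b)=0$, then $f_i^{(k)}G(b)-G(\tf_i^kb)$ is a combination of vectors $G(b')$ with $\varepsilon_i(b')>k$. The coefficients are Laurent polynomials.
\end{itemize}

Let $\mathbb V(\la)$ be the level-zero extremal weight module of $\mathbf U$, with crystal $\mathcal B(\la)$ and extremal vectors $S_yu_\la$ for $y\in W_\af$. Put $V_y=\mathbf U^+S_yu_\la$. Set $i\star y=r_iy$ if $\pair{\alpha_i^\vee}{y\la}>0$, and $i\star y=y$ otherwise. Let $A$ be the tensor product, over $i\in I$, of the rings of symmetric polynomials in $m_i$ variables. Let $A_+$ be its ideal of positive degree, and $\mathcal S$ its basis of products of Schur polynomials.

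\begin{theorem}[\cite{K05,BN,INS,NS,NNS}]\label{thm:known}
\leavevmode
\begin{enumerate}
\item The subspace $V_y$ is based, say with crystal $B_y$, and $V_y^1=U(\n_\af)S_yu_\la$. An $i$-string meeting $B_y$ either lies in $B_y$ or meets it in its highest element only. We have $F_iB_y=B_{i\star y}$, and hence $\sD_i\ch V_y=\ch V_{i\star y}$.
\item There is a map $\cl:\mathcal B(\la)\to\QLS(\la)$ which commutes with the crystal operators and preserves weights modulo $\delta$.
\item The ring $\Z\mathcal S$ acts on $\mathbb V(\la)$, an element of degree $n$ having weight $n\delta$. The action commutes with the $e_i$, the $f_i$ and the bar involution. It preserves the crystal lattice and the integral form.
\item For each $y$ and $\eta\in\QLS(\la)$ there is $b_y(\eta)\in B_y$, of weight $\wt\eta-\Deg_{y\la}(\eta)\delta$, such that $s\mapsto sG(b_y(\eta))$ is a bijection from $\mathcal S$ onto $\{G(b)\mid b\in B_y,\ \cl b=\eta\}$.
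\end{enumerate}
\end{theorem}

Part (1) is in \cite[\S2]{K05}. The action of the Schur polynomials on the global basis is described in \cite[Theorem 4.16]{BN}, and the relation with paths in \cite{INS}. The elements of $B_y$ over $\eta$ and their weights are determined in \cite{NS} and \cite[\S5]{NNS}. The last two papers treat $\mathbf U^-$; one passes to $\mathbf U^+$ by exchanging $e_i$ and $f_i$.

Part (4) gives $\ch V_y=Q_{y\la}/(q)_\la$. The module $V^1_{w_0}$ is a quotient of $\WW(\la)$, so \eqref{eq:mac} and \eqref{eq:weyl} give $V^1_{w_0}\cong\WW(\la)$.

\section{A lift of the fusion product}\label{s3}

\subsection{Generalized Demazure modules}

\begin{definition}\label{def:datum}
Let $r_{i_1}\cdots r_{i_l}$ be a reduced expression in $W_\af$, and let $\La^1,\dots,\La^l$ be dominant affine weights, possibly zero. Put $v_k=r_{i_1}\cdots r_{i_k}$. Assume that, for all $k$,
\begin{equation}\label{eq:datum}
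v_{k-1}\alpha_{i_k}\in\Phi^++\Z_{\ge0}\delta,\qquad
\pair{\alpha_i^\vee}{v_k\La^k}\le0\quad(i\in I).
\end{equation}
Let $u_D=u_{v_1\La^1}\otimes\cdots\otimes u_{v_l\La^l}$ be the tensor product of extremal vectors in the corresponding irreducible $\g_\af$-modules. We call $D=U(\n_\af)u_D$ a \emph{generalized Demazure module}.
\end{definition}

The vector $u_D$ is killed by $\n^-[z]$ and $z\h[z]$. So $D$ is a finite-dimensional $\g[z]$-module, which we grade by placing $u_D$ in degree zero. We write $\gamma=\sum_kv_k\La^k$ for the affine weight of $u_D$.

\begin{example}\label{ex:D}
(a) Take a reduced word for $w_0$, and $\La^l=\ell\La_0+\mu$ with $\ell\ge\pair{\theta^\vee}{\mu}$. Let the other $\La^k$ be zero. Then $D=V(\mu)$.

(b) Every $\g$-stable Demazure module $U(\n_\af)u_{v\La}$ occurs. Indeed, choose $v$ shortest in its coset, put $\La^l=\La$, and let the other $\La^k$ be zero. The second condition in \eqref{eq:datum} is $\g$-stability. The first follows because each $v_{k-1}\alpha_{i_k}^\vee$ is negative on $v\La$. By \cite{FoL}, this includes the graded KR modules $W^{r,c_r\ell}$ of highest weight $c_r\ell\om_r$, where $c_r=(\theta,\theta)/(\alpha_r,\alpha_r)$.
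\end{example}

Following \cite{LLM}, let $\cD_l$ be the trivial one-element crystal, and put
\[
\cD_{k-1}=F_{i_k}(u_{\La^k}\otimes\cD_k),\qquad \cD=\cD_0 .
\]
We attach an element $y(\pi)\in W_\af$ to each $\pi\in\cD_k$. On $\cD_l$ its value is $v_l^{-1}w_0$. For $\pi\in\cD_{k-1}$, write $\te_{i_k}^{\max}\pi=u_{\La^k}\otimes\pi'$ with $\pi'\in\cD_k$, and set
\begin{equation}\label{eq:y}
y(\pi)=\begin{cases}y(\pi')&\text{if }\varphi_{i_k}(\pi)>0,\\ i_k\star y(\pi')&\text{if }\varphi_{i_k}(\pi)=0.\end{cases}
\end{equation}

\subsection{The crystal of the lift}

Define
\[
N_l=V_{v_l^{-1}w_0},\qquad
N_{k-1}=F_{i_k}(u_{\La^k}\otimes N_k)\subset V(\La^k)\otimes\cdots\otimes V(\La^l)\otimes\mathbb V(\la).
\]
These are based $\mathbf U^+$-submodules, by (G1) and (G2).

\begin{lem}\label{lem:fiber}
Let $\mathcal C$ be an $\te_i$-stable subset of a tensor product of highest weight crystals. Suppose that $C=\bigsqcup_{\pi\in\mathcal C}\pi\otimes B_{y_\pi}$ is $\te_i$-stable. Then $F_iC=\bigsqcup_{\pi\in F_i\mathcal C}\pi\otimes B_{y'_\pi}$, where, with $\pi^\circ=\te_i^{\max}\pi$,
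\[
y'_\pi=y_{\pi^\circ}\ \text{ if }\varphi_i(\pi)>0,\qquad
y'_\pi=i\star y_{\pi^\circ}\ \text{ if }\varphi_i(\pi)=0 .
\]
\end{lem}

\begin{proof}
An element lies in $F_iC$ exactly when its image under $\te_i^{\max}$ lies in $C$. The tensor product rule gives
\[
\te_i^{\max}(\pi\otimes b)=\pi^\circ\otimes\te_i^{\,j}b,\qquad j=\max(0,\varepsilon_i(b)-\varphi_i(\pi)).
\]
If $\varphi_i(\pi)=0$, then $\te_i^{\,j}b\in B_y$ means that $b\in F_iB_y=B_{i\star y}$. If $\varphi_i(\pi)>0$, then either $j=0$, or $\te_i^{\,j}b$ is not the highest element of its string. In both cases Theorem~\ref{thm:known}(1) shows that $\te_i^{\,j}b\in B_y$ if and only if $b\in B_y$.
\end{proof}

\begin{prop}\label{prop:crystal}
We have $B(N_k)=\bigsqcup_{\pi\in\cD_k}\pi\otimes B_{y(\pi)}$ and $\ch N_{k-1}=\sD_{i_k}(e^{\La^k}\ch N_k)$.
\end{prop}

\begin{proof}
The first claim follows from Lemma~\ref{lem:fiber} by descending induction on $k$.

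Define operators $\sD_\pi$ in parallel with \eqref{eq:y}: take the identity on $\cD_l$, and then $\sD_{\pi'}$ or $\sD_{i_k}\sD_{\pi'}$ in the two cases. Thus $\ch V_{y(\pi)}=\sD_\pi\ch N_l$. The second claim follows from the operator identity
\begin{equation}\label{eq:op}
\sD_{i_{k+1}}e^{\La^{k+1}}\cdots\sD_{i_l}e^{\La^l}=\sum_{\pi\in\cD_k}e^{\wt\pi}\,\sD_\pi .
\end{equation}
To prove it, let $\La'$ be dominant. The proof of Lemma~\ref{lem:fiber} applies to the Demazure crystals in $B(\La')$ as well. Run the construction with $\{u_{\La'}\}$ in place of $B(N_l)$. The resulting crystal has character $\sum_\pi e^{\wt\pi}\sD_\pi e^{\La'}$. It is also the crystal $\cD_k$ formed with $\La^l+\La'$ in place of $\La^l$. By the character formula for generalized Demazure crystals \cite{LLM,Jo2}, its character is the left side of \eqref{eq:op} applied to $e^{\La'}$.

So the two sides agree on every $e^{\La'}$. Both are finite combinations of elements of $W_\af$ with rational functions as coefficients. The maps $\La'\mapsto e^{w\La'}$, for $w\in W_\af$, are distinct characters of the monoid of dominant weights. They are therefore linearly independent, and \eqref{eq:op} follows.
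\end{proof}

\subsection{Specialization and freeness}

\begin{lem}\label{lem:spec}
Let $N$ be a based $\mathbf U^+$-submodule such that $F_iN$ has finite-dimensional weight spaces. Then $(F_iN)^1=\sum_kf_i^kN^1$.
\end{lem}

\begin{proof}
The right side is contained in the left side. Let $b\in F_iB(N)$ and $k=\varepsilon_i(b)$, so that $\te_i^kb\in B(N)$. By (G2) and (G3), the difference $G(b)-f_i^{(k)}G(\te_i^kb)$ is an integral combination of vectors $G(b')$ with $b'\in F_iB(N)$ and $\varepsilon_i(b')>k$. Now use descending induction on $k$ in each weight space.
\end{proof}

\begin{prop}\label{prop:free}
Let $\MM=U(\g[z])(u_D\otimes w_\la)\subset D\otimes\WW(\la)$. Then $\MM=N_0^1$. It is a free $A$-module, where $A$ acts on the second factor. A basis is given by the specializations of
\[
G\bigl(\pi\otimes b_{y(\pi)}(\eta)\bigr),\qquad \pi\in\cD,\ \eta\in\QLS(\la).
\]
\end{prop}

\begin{proof}
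The weight spaces of the $N_k$ are finite-dimensional, by Proposition~\ref{prop:crystal}. Put
\[
n_k=\Bigl(\bigotimes_{j>k}u_{v_k^{-1}v_j\La^j}\Bigr)\otimes S_{v_k^{-1}w_0}u_\la .
\]
We show by descending induction that $N_k^1=U(\n_\af)n_k$. For $k=l$ this is Theorem~\ref{thm:known}(1).

Assume it for $k$, and let $i=i_k$ and $n=u_{\La^k}\otimes n_k$. Every tensor factor of $n$ is extremal, and $\alpha_i^\vee$ is nonnegative on its weight. For the factors from highest weight modules, this holds because the word is reduced. For the last factor, \eqref{eq:datum} gives
\[
\pair{\alpha_i^\vee}{v_k^{-1}w_0\la}=-\pair{v_{k-1}\alpha_i^\vee}{w_0\la}\ge0 .
\]
Hence $n$ generates an irreducible module over the $i$-th copy of $\mathfrak{sl}_2$, with lowest weight vector $n_{k-1}$. By Lemma~\ref{lem:spec} and the PBW theorem,
\[
N_{k-1}^1=U(\C f_i\oplus\C\alpha_i^\vee\oplus\n_\af)\,n=U(\n_\af)n_{k-1}.
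\]
Since $n_0=u_D\otimes w_\la$ is a weight vector killed by $\n^-$, we obtain $N_0^1=\MM$.

Let $s\in\mathcal S$ act on the last tensor factor. This action commutes with the $e_i$ and $f_i$, and preserves the crystal lattice and the integral form. It also commutes with the bar involution. This follows from (G1) by induction on the number of factors, because $u_\La\otimes M$ generates $V(\La)\otimes M$.

Suppose that $sG(b)=G(b')$. Then $sG(\pi\otimes b)$ is bar-invariant and integral, lies in the crystal lattice, and reduces to $\pi\otimes b'$. It therefore equals $G(\pi\otimes b')$. By Theorem~\ref{thm:known}(4) and Proposition~\ref{prop:crystal}, the vectors $sG(\pi\otimes b_{y(\pi)}(\eta))$ run through the global basis of $N_0$ without repetition.
\end{proof}

Taking $\la=0$ shows that $\cD$ is the crystal of $D$. In particular $\dim D=|\cD|$.

\section{Models for fusion products and the energy function}\label{s4}

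\subsection{The general model}

\begin{definition}\label{def:energy}
For $\pi\in\cD$ and $\eta\in\QLS(\la)$, the \emph{energy} of $\pi\otimes\eta$ is
\[
\Deg(\pi\otimes\eta)=\Deg_{y(\pi)\la}(\eta)-\pair{d}{\wt\pi-\gamma}.
\]
\end{definition}

\begin{theorem}\label{thm:main}
Let $D$ be a generalized Demazure module. Let $\la=\la_1+\dots+\la_p$ with all $\la_k$ dominant, for instance fundamental.
\begin{enumerate}
\item At any distinct points, the fusion product $D*W(\la_1)*\cdots*W(\la_p)$ is isomorphic to $M(D,\la):=\MM/A_+\MM$. It therefore depends neither on the points nor on the decomposition of $\la$.
\item The energy is constant on the classical components of $\cD\otimes\QLS(\la)$.
\item The multiplicity of $V(\nu)$ in degree $n$ of $M(D,\la)$ is the number of classical components of $\cD\otimes\QLS(\la)$ with highest weight $\nu$ and energy $-n$.
\end{enumerate}
\end{theorem}

\subsection{Proof of Theorem~\ref{thm:main}}

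(1) We may place $D$ at the point $0$. Put $m=u_D\otimes w_\la$. The universal property of $\WW(\la)$ gives a homomorphism
\[
\psi:\MM\longrightarrow T=D\otimes W(\la_1)^{c_1}\otimes\cdots\otimes W(\la_p)^{c_p}
\]
which sends $m$ to the cyclic vector $m'$. The $\h$-weight space of $m'$ is one-dimensional, so $\psi(Am)=\C m'$.

Let $a\in U(\g[z])$ be homogeneous of degree $n$, with $am\in A_+\MM$. Then $am=\sum_ja_js_jm$, with $s_j\in A_+$ and $a_j\in U(\g[z])_{\le n-1}$. Applying $\psi$ gives $am'\in U(\g[z])_{\le n-1}m'$. So the fusion product is a quotient of $\MM/A_+\MM$. By Proposition~\ref{prop:free} and \eqref{eq:weyl}, the latter has dimension $|\cD|\cdot|\QLS(\la)|=\dim T$. Hence the two are isomorphic.

(2) The module $\MM$ is $\g$-stable. By Lemma~\ref{lem:spec}, $F_iB(N_0)=B(N_0)$ for $i\in I$, and likewise $F_i\cD=\cD$. The map $\mathrm{id}\otimes\cl:B(N_0)\to\cD\otimes\QLS(\la)$ commutes with the classical crystal operators. These operators thus induce bijections between its fibers, and they preserve the coefficient of $\delta$ in the weight. By Theorem~\ref{thm:known}(4), the least such coefficient in the fiber over $\pi\otimes\eta$ is $\pair{d}{\gamma}-\Deg(\pi\otimes\eta)$. This proves (2).

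(3) By Proposition~\ref{prop:free}, $M(D,\la)$ has a basis indexed by $\cD\otimes\QLS(\la)$. The vector indexed by $\pi\otimes\eta$ has the same classical weight as $\pi\otimes\eta$, and has degree $-\Deg(\pi\otimes\eta)$. Now apply (2) and compare characters in each degree. \qed

\subsection{Description of the energy function for an irreducible factor}

Let $D=V(\mu)$, as in Example~\ref{ex:D}(a), and write $M(\mu,\la)=M(D,\la)$. As a classical crystal, $\cD$ is the crystal $B(\mu)$ of LS paths of shape $\mu$ \cite{Li}. For $\pi\in B(\mu)$, let $\kappa(\pi)$ be the \emph{longest} element of $W$ such that $\kappa(\pi)\mu$ is the final direction of $\pi$. Let $W_\mu$ be the stabilizer of $\mu$, with longest element $w_\mu$. A path $\eta$ is \emph{$\mu$-dominant} if $\mu+\eta(t)$ is dominant for all $t\in[0,1]$.

\begin{theorem}\label{thm:irr}
\leavevmode
\begin{enumerate}
\item Let $\pi\in B(\mu)$, and let $\eta\in\QLS(\la)$ have initial direction $x_1$. Then
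\[
\Deg(\pi\otimes\eta)=\Deg(\eta)-\wt_\la\bigl(x_1\Rightarrow\lfloor\kappa(\pi)\rfloor\bigr).
\]
\item With the sum taken over the $\mu$-dominant paths $\eta\in\QLS(\la)$,
\[
\gch M(\mu,\la)=\sum_\eta q^{\,\wt_\la(x_1\Rightarrow\lfloor w_\mu\rfloor)-\Deg(\eta)}\ \ch V(\mu+\wt\eta).
\]
\item Let $v$ be a highest weight vector of $W(\mu+\la)$. Then $M(\mu,\la)$ is the quotient of $W(\mu+\la)$ by the relations
\begin{equation}\label{eq:rel}
(f_\beta\otimes z)^{\pair{\beta^\vee}{\la}+1}v=0\qquad(\beta\in\Phi^+).
\end{equation}
\end{enumerate}
\end{theorem}

Thus the extra factor contributes one more turn of the quantum LS path, at time $0$.

\begin{proof}
(1) Put $\xi(\pi)=y(\pi)\la$. We must show that $\xi(\pi)=\kappa(\pi)\la$. The set $B_y$ determines $y\la$, which is its lowest weight. Since $F_iB(N_0)=B(N_0)$, Lemma~\ref{lem:fiber} gives, for \emph{every} $i\in I$ and with $\pi^\circ=\te_i^{\max}\pi$,
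\begin{equation}\label{eq:rec}
\xi(\pi)=\xi(\pi^\circ)\ \text{ if }\varphi_i(\pi)>0,\qquad
\xi(\pi)=i\star\xi(\pi^\circ)\ \text{ if }\varphi_i(\pi)=0 .
\end{equation}

Let $\pi$ be the highest path. The recursion \eqref{eq:y} starts at $v_l^{-1}w_0=1$ and uses only reflections in $W_\mu$, so $\xi(\pi)\in W_\mu\la$. By \eqref{eq:rec}, $i\star\xi(\pi)=\xi(\pi)$ whenever $r_i\in W_\mu$. Hence $\xi(\pi)=w_\mu\la=\kappa(\pi)\la$.

It remains to check that $\kappa(\pi)\la$ also satisfies \eqref{eq:rec}. Put $\kappa=\kappa(\pi^\circ)$. Along an $i$-string of LS paths, the final direction changes only at the last step, where $\kappa\mu$ is replaced by $i\star\kappa\mu$. This settles the case $\varphi_i(\pi)>0$, so let $\varphi_i(\pi)=0$. If $\pair{\alpha_i^\vee}{\kappa\mu}>0$, then $\kappa(\pi)=r_i\kappa>\kappa$, and so $\pair{\alpha_i^\vee}{\kappa\la}\ge0$. Otherwise $\kappa(\pi)=\kappa$. Then $r_i\kappa<\kappa$, because $\kappa$ is longest in its coset, and so $\pair{\alpha_i^\vee}{\kappa\la}\le0$. In both cases $\kappa(\pi)\la=i\star\kappa\la$.

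(2) The element $\pi\otimes\eta$ is classically highest exactly when $\pi$ is the highest path and $\eta$ is $\mu$-dominant. Apply (1) and Theorem~\ref{thm:main}(3).

(3) Let $M'$ be the quotient in question. The relations \eqref{eq:rel} hold for the product of the highest weight vectors in $V(\mu)\otimes W(\la)^c$. Indeed, $f_\beta\otimes z$ acts only on the second factor, and $\la-k\beta$ is not a weight of it for $k>\pair{\beta^\vee}{\la}$. So $M(\mu,\la)$ is a quotient of $M'$. It suffices to construct a linear surjection in the other direction.

By \cite{FM}, the cyclic $\n_\af$-module defined by $\n v=0$, $z\h[z]v=0$ and \eqref{eq:rel} has dimension $\dim W(\la)$. The cyclic module $N_l^1/A_+N_l^1$ has the same $\h$-character as $W(\la)$. Its generator, of weight $\la$, therefore satisfies these relations, and they define it. We obtain an $(\h\oplus\n_\af)$-homomorphism
\[
\phi:u_{\La^l}\otimes N_l^1\longrightarrow M'
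\]
which sends the generator to $v$ and vanishes on $A_+$-multiples.

We extend $\phi$ successively from $u_{\La^k}\otimes N_k^1$ to $N_{k-1}^1$. Recall the following fact \cite{Jo1}. Let $L$ be a Borel submodule of a finite-dimensional $\mathfrak{sl}_2$-module. Then the universal finite-dimensional $\mathfrak{sl}_2$-module receiving a Borel homomorphism from $L$ has character $\sD\ch L$, where $\sD$ is the Demazure operator. Apply this for $i_k\in I$, in each degree. By Lemma~\ref{lem:spec} and Proposition~\ref{prop:crystal}, the universal module for $u_{\La^k}\otimes N_k^1$ is $N_{k-1}^1$. So $\phi$ extends to an $\mathfrak{sl}_2$-homomorphism on $N_{k-1}^1$.

The extension is $\n_\af$-linear, because $f_{i_k}$ normalizes the sum of the positive root spaces other than that of $\alpha_{i_k}$. It vanishes on $A_+$-multiples, because $A$ commutes with $f_{i_k}$. In the end we obtain an $\n_\af$-linear map $\MM/A_+\MM\to M'$. Its image contains the lowest weight vector of $M'$, so it is onto.
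\end{proof}

\begin{example}
Let $\g=\mathfrak{sl}_N$ and $\la=n\om_1$. Quantum LS paths are words $a_1\cdots a_n$ in $1,\dots,N$, and $\wt_\la(b\Rightarrow a)$ is $n$ if $b>a$ and $0$ otherwise. The graded multiplicity of $V(\nu)$ in $V(\mu)*\C^N*\cdots*\C^N$ is therefore
\[
\sum_T\ \prod_{\substack{0\le u<n\\ a_{u+1}>a_u}}q^{\,n-u}.
\]
Here $T$ runs over the standard tableaux of shape $\nu/\mu$, and $a_u$ is the row containing $u$. The number $a_0$ counts the rows, among the $N$ rows of $\mu$, of length $\mu_1$.
\end{example}

\section{Macdonald polynomials}\label{s5}

\begin{theorem}\label{thm:char}
Let $D$ be a generalized Demazure module, and let $\ell$ be the level of $\gamma$. Then
\[
\gch M(D,\la)=q^{-\pair{d}{\gamma}}e^{-\ell\La_0}\,
\sD_{i_1}e^{\La^1}\cdots\sD_{i_l}e^{\La^l}\,Q_{v_l^{-1}w_0\la}.
\]
In particular, \eqref{eq:intro} holds for all dominant $\mu$ and $\la$.
\end{theorem}

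\begin{proof}
By Proposition~\ref{prop:free}, $\gch M(D,\la)=(q)_\la\,q^{-\pair{d}{\gamma}}e^{-\ell\La_0}\ch N_0$. Now use Proposition~\ref{prop:crystal} and the equality $\ch N_l=Q_{v_l^{-1}w_0\la}/(q)_\la$. For $D=V(\mu)$ the result is $\sD_{w_0}(e^\mu Q_\la)$, which gives \eqref{eq:intro} by \eqref{eq:mac} and Theorem~\ref{thm:main}(1).
\end{proof}

For $\mu=0$, Theorem~\ref{thm:irr}(1) gives the energy of \cite{LNSSS}, and the character is $P_\la(q,0)$. When $\mu$ is far from the walls, every path is $\mu$-dominant. The graded multiplicity of $V(\mu+\nu)$ is then the coefficient of $e^\nu$ in $w_0E_{w_0\la}(q^{-1},\infty)$. So the specializations $t=0$ and $t=\infty$ are the two extremes of one family of fusion products.

For a multi-column KR factor, let $t_r$ be the translation by $w_0\om_r^\vee$ in the extended affine Weyl group. Write $t_r=v\tau$, with $v\in W_\af$ and $\tau$ of length zero, and put $\sD_{t_r}=\sD_v\tau$. Normalize the invariant form by $(\theta,\theta)=2$.

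\begin{cor}
For every $r\in I$ and $\ell\ge0$,
\[
\gch\bigl(W^{r,c_r\ell}*W(\la)\bigr)=
q^{\pair{\om_r^\vee}{\la}+\ell(\om_r^\vee,\om_r^\vee)/2}\;
e^{-\ell\La_0}\,\sD_{t_r}\bigl(e^{\ell\La_0}P_\la(q,0)\bigr).
\]
\end{cor}

\begin{proof}
By \cite{FoL}, $W^{r,c_r\ell}$ is the Demazure module with extremal weight $\gamma=t_r(\ell\La_0)$. Use a reduced word for $v$, with $\La^l=\tau(\ell\La_0)$ and the other $\La^k$ zero. We have $\pair{d}{\gamma}=-\ell(\om_r^\vee,\om_r^\vee)/2$ and $v^{-1}w_0\la=\tau w_0\la+\pair{\om_r^\vee}{\la}\delta$. Diagram automorphisms permute the modules generated over $\mathbf U^+$ by extremal vectors. Hence $Q_{v^{-1}w_0\la}=q^{\pair{\om_r^\vee}{\la}}\,\tau Q_{w_0\la}$, and Theorem~\ref{thm:char} applies.
\end{proof}

For $\ell=0$ this is an eigenvalue equation for $P_\la(q,0)$. For $\ell>0$ it should be compared with the difference operators that Di Francesco and Kedem constructed in classical types \cite{DK2}.

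\begin{remark}
The restriction to one column in \eqref{eq:intro} is necessary. For $\mathfrak{sl}_2$ and $m\ge2$, the product $V(m\om)*V(2\om)$ has $V((m+2-2k)\om)$ in degree $k$, for $k=0,1,2$. A formula $\sD_1(e^{m\om}E)$ for all $m$ would force $E=e^{2\om}+q+q^2e^{-2\om}$. For $m=0$ it would give $\ch V(2\om)+q-q^2$, which is not a graded character.
\end{remark}

\section{Dependence on the points}\label{s6}

\subsection{Several irreducible factors}

Let $\g$ be of type $D_4$, with trivalent node $2$. Put
\[
L_0=V(\om_2),\quad L_1=V(\om_3+\om_4),\quad L_3=V(\om_1+\om_4),\quad L_4=V(\om_1+\om_3).
\]

\begin{theorem}\label{thm:counter}
The graded character of the fusion product of twelve copies of $V(2\rho)$ and two copies of each of $L_0,L_1,L_3,L_4$ depends on the choice of the twenty distinct points.
\end{theorem}

Consequently, no function on the tensor product of the crystals computes the fusion grading for all choices of points.

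There are four ways to write $\theta=\alpha_1+2\alpha_2+\alpha_3+\alpha_4$ as a sum of two positive roots. They are $\theta=\beta_m+\beta'_m$ for $m\in\{0,1,3,4\}$, where $\beta_0=\alpha_2$ and $\beta_m=\alpha_2+\alpha_m$ for $m\ne0$. Let $v_k$ be the highest weight vector of $L_k$, and put
\[
R_k=\Bigl\{(p_m)\in\C^4\ \Big|\ \sum_mp_mf_{\beta_m}f_{\beta'_m}v_k\in\C f_\theta v_k\Bigr\}.
\]
Note that $f_{\beta'_m}v_k\neq0$ for all $m$ and $k$. Also, $f_{\beta_m}v_k=0$ exactly when $k\ne0$ and $m\in\{0,k\}$.

\begin{lem}\label{lem:R}
After rescaling the root vectors, $R_0=\C(1,1,1,1)$. For $k\ne0$, the space $R_k$ is defined by $p_m=0$ for $m\notin\{0,k\}$.
\end{lem}

\begin{proof}
In the adjoint module $L_0$, the vectors $f_{\beta_m}f_{\beta'_m}v_0$ and $f_\theta v_0$ are nonzero multiples of $\beta_m^\vee$ and $\theta^\vee$. The $\beta_m^\vee$ form a basis of $\h$, and $\theta^\vee=\beta_1^\vee+\beta_3^\vee+\beta_4^\vee-\beta_0^\vee$. This gives $R_0$.

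By symmetry it remains to treat $k=1$. For $m=0,1$ we have $f_{\beta_m}v_1=0$, so $f_{\beta_m}f_{\beta'_m}v_1\in\C f_\theta v_1$. Write $v_1=v\otimes v'\in V(\om_3)\otimes V(\om_4)$. The vectors for $m=3$ and $m=4$ have the nonzero components $f_{\beta_3}v\otimes f_{\beta'_3}v'$ and $f_{\beta'_4}v\otimes f_{\beta_4}v'$, respectively. Each of these pairs of weights occurs neither in the other vector nor in $f_\theta v_1$. So the two vectors are independent modulo $f_\theta v_1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:counter}]
Let $T$ be the tensor product of all twenty factors. Let $T'$ be that of the eight factors $L_k$, placed at $c_1,\dots,c_8$, and let $v'$ be its highest weight vector. Let $g(z)$ be the monic polynomial of degree $12$ which vanishes at the other points.

\emph{Step 1: removing the factors $V(2\rho)$.}
Put $U=U(\n^-[z])$ and $U'=U(\n^-\otimes g\C[z])$, both filtered by the degree in $z$. The fusion filtration is obtained by applying the $U_{\le n}$ to the highest weight vector. Say that a weight vector has \emph{depth} $\zeta$ if its weight is the highest weight minus $\zeta$.

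The surjection $U\otimes_{U'}\C=U(\n^-)^{\otimes12}\to V(2\rho)^{\otimes12}$ is bijective in depths $\zeta\le\theta$, since the relations of $V(2\rho)$ have depths $3\alpha_i$. By the tensor identity, $T=U\otimes_{U'}T'$ in these depths.

The PBW monomials $a$ in the $f_\beta\otimes z^j$ with $j<12$ form a basis of $U$ as a filtered right $U'$-module. Let $\zeta(a)$ be minus the weight of $a$. Let $r(n,\zeta)$ be the dimension of $U'_{\le n}v'$ in depth $\zeta$. Then the $35$th term of the fusion filtration has dimension
\[
\sum_a r\bigl(35-\deg a,\ \theta-\zeta(a)\bigr)
\]
in depth $\theta$. Each summand is the rank of a matrix depending polynomially on the points, so it never exceeds its generic value. It therefore suffices to show that $r(35,\theta)$ is not constant.

\emph{Step 2: a linear system.}
Since $35<3\cdot12$, only products of at most two root vectors contribute to $r(35,\theta)$. By interpolation, the single root vectors give the $8$-dimensional space $T'_1$ obtained by applying $f_\theta$ to one factor of $v'$ at a time.

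Encode $(f_{\beta_m}\otimes gz^a)(f_{\beta'_m}\otimes gz^b)$ by the monomial $t^au^b$ in position $m$. A combination of these products is then a quadruple $(P_m(t,u))$ of polynomials of degree at most $11$. Let $K$ be the space of quadruples which send $v'$ into $T'_1$. We must show that $\dim K$ is not constant.

Let $S_m$ be the set of $j$ for which $f_{\beta_m}$ does not kill the $j$-th factor of $v'$. Thus $S_0$ consists of the two factors $L_0$, and $|S_m|=6$ for $m\neq0$. Separating the weights of the eight factors, we find that $(P_m)\in K$ if and only if
\begin{enumerate}
\item[(a)] $P_m(c_j,c_{j'})=0$ whenever $j\in S_m$ and $j'\ne j$;
\item[(b)] $(P_m(c_j,c_j))_m\in R_k$ whenever the $j$-th factor is $L_k$.
\end{enumerate}

\emph{Step 3: reduction to one variable.}
Put
\[
H(t)=\prod_{j=1}^8(t-c_j),\qquad H_m(t)=\prod_{j\in S_m}(t-c_j),\qquad F(t,u)=\frac{H(t)-H(u)}{t-u}.
\]
Let $K_0$ be the space of quadruples, of degree at most $11$, with each $P_m$ in the ideal $(H_m(t),H(u))$. By Lemma~\ref{lem:R}, $K_0\subset K$. Its dimension does not depend on the points.

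The polynomial $F$ has total degree $7$, is monic of degree $7$ in $u$, and vanishes at $(c_j,c_{j'})$ for $j\ne j'$. Suppose that $P_m$ satisfies (a), and divide it by $F$ and $H_m(t)$. The remainder has degree less than $7$ in $u$ and less than $|S_m|$ in $t$. For $t=c_j$ with $j\in S_m$, it has seven zeros in $u$. So the remainder is zero.

Moreover $(t-u)F\in(H_m(t),H(u))$. Modulo $K_0$, condition (a) therefore says that $P_m=p_m(t)F$ with $\deg p_m\le4$. The polynomial $p_m$ is unique for $m\ne0$, and $p_0$ is unique modulo the quadratic $H_0$. As $F(c_j,c_j)\ne0$, condition (b) says that $(p_m(c_j))_m\in R_k$.

\emph{Step 4: the jump.}
Let $g_k$ be the monic quadratic vanishing at the two points of the factors $L_k$. By Lemma~\ref{lem:R}, the conditions at the factors $L_1,L_3,L_4$ say that
\[
p_m=a_m\,g_1g_3g_4/g_m\qquad(m=1,3,4)
\]
for constants $a_m$. The conditions at the factors $L_0$ determine $p_0$ modulo $H_0$. They also require that
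\[
(a_1,a_3,a_4)\in\C\,\bigl(g_1(c),g_3(c),g_4(c)\bigr)\quad\text{for both roots $c$ of $g_0$.}
\]
If $g_1,g_3,g_4$ are linearly independent, these two lines are distinct, and $K=K_0$. Now place the pairs of factors $L_0,L_1,L_3,L_4$ at $\pm1,\pm2,\pm3,\pm4$, respectively. Then every $g_k$ is even, the two lines coincide, and $\dim K/K_0=1$.
\end{proof}

\subsection{An arbitrary extra factor}

Some hypothesis on $D$ is needed in Theorem~\ref{thm:main}, even with only two KR factors.

\begin{prop}\label{prop:counter}
Let $\g=\mathfrak{sl}_4$. There is a graded quotient $M$ of a local Weyl module such that the isomorphism class of $M*W(\om_1)*W(\om_3)$, taken at the points $0,c,c'$, depends on $c/c'$.
\end{prop}

\begin{proof}
The elements $a_k=f_{\alpha_1}\otimes z^k$ and $b_k=f_{\alpha_3}\otimes z^k$ commute. We consider only monomials of $z$-degree at most $9$, with at most two factors $a$ and at most two factors $b$. For large $N$, they give independent vectors when applied to the highest weight vector $v$ of $W(N\om_1+N\om_3)$; see \cite{CL}. Let $M$ be the quotient by the submodule generated by
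\[
\bigl((a_1a_3-a_2^2)\,b_1^2+a_1^2\,(b_1b_3-b_2^2)\bigr)v .
\]

For $j,k\ge1$, encode $a_j$ by $t^{j-1}$ and $a_ja_k$ by $t_1^{j-1}t_2^{k-1}+t_1^{k-1}t_2^{j-1}$. Encode the $b$'s in the same way, using variables $u$. Our relation becomes $2(\Delta_t+\Delta_u)$, where $\Delta_t=(t_1-t_2)^2$ and $\Delta_u=(u_1-u_2)^2$. The algebra $z\h[z]$ acts by multiplication by power sums. The element $e_{\alpha_1}\otimes z^k$ sends $P(t_1,t_2)$ to $-t^{k+1}P(t,t)$, and kills monomials with a single factor $a$. The same holds for $\alpha_3$ and the $b$'s.

So, in our range, the relations of $M$ are spanned by the $\C[a_0,b_0]$-multiples of
\[
J_{12}=(t\Delta_u),\qquad J_{21}=(u\Delta_t),\qquad
J_{22}=\{\Delta_tP_1+\Delta_uP_2\mid P_1(0)=P_2(0)\}.
\]
The subscripts count the factors $a$ and $b$. In this range $a_0$ and $b_0$ act freely on $M$. By taking leading terms in $a_0,b_0$, we see that the relations of the cyclic vector of the tensor product are also spanned by $\C[a_0,b_0]$-multiples of relations not involving $a_0,b_0$. A polynomial $P$ of type $(2,2)$ is such a relation if and only if
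\[
P\in J_{22},\qquad P|_{t_2=c}\in J_{12},\qquad P|_{u_2=c'}\in J_{21},\qquad P|_{t_2=c,\,u_2=c'}=0 .
\]

Let $\deg P\le5$, which corresponds to $z$-degree at most $9$. Put $H_t=(t_1-c)(t_2-c)$ and $H_u=(u_1-c')(u_2-c')$. The first three conditions show that $\Delta_tH_t$ divides $P|_{u_1=u_2}$, and that $\Delta_uH_u$ divides $P|_{t_1=t_2}$. Hence
\[
P=\Delta_tH_t\,l_1+\Delta_uH_u\,l_2+\Delta_t\Delta_u\,l_3,
\]
with each $l_j$ of degree at most one in $t_1+t_2$ and $u_1+u_2$. The fourth condition gives $l_3=0$. The third and second give $l_1=k_1(u_1+u_2-c')$ and $l_2=k_2(t_1+t_2-c)$ for constants $k_1,k_2$. The first then says that $k_1c=k_2c'$.

Up to a scalar, the fusion product therefore has exactly one relation of this type and of degree $9$, namely
\[
c'\,\Delta_t\,t_1t_2\,(u_1+u_2)+c\,\Delta_u\,u_1u_2\,(t_1+t_2).
\]
This relation determines $c/c'$. Since the highest weight vector is unique up to a scalar, its annihilator is an invariant of the module.
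\end{proof}

\end{document}
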